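\documentclass{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{mathptmx}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem*{thma}{Theorem A}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}

\begin{document}

\title{Automorphisms of ordered sets of height two\\ or bounded width}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $P$ be a finite ordered set with $n\geq 2$ elements. Write $\End~P$ for the
set of order-preserving maps $P\to P$ and $\Aut~P$ for the group of bijective
ones, and put
\[
\rho(P)=\frac{|\Aut~P|}{|\End~P|}.
\]
The {\em height} and {\em width} of $P$ are the largest numbers of elements in a
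chain and in an antichain. We call $P$ {\em graded} if all its maximal chains
have the same length.

Rival and Rutkowski \cite{RR} asked whether $\rho(P)$ must tend to zero as
$n\to\infty$. The affirmative answer is known as the Automorphism Conjecture,
and it has been studied class by class. It holds for lattices \cite{LW}, for
interval orders and in dimension two \cite{S1}, and for sets of bounded height
with a least element \cite{B}. Recent work has concentrated on bounded width.
B\'ona and Martin \cite{BM} treated graded sets with at most four elements of
each rank, and Schr\"oder \cite{S2} treated all sets of width at most eleven.
At the other extreme, the case of height two is recorded as unresolved in
\cite{BM}. We settle the cases of height two and of bounded width.

\begin{thm}[Main Theorem]\label{main}
\
\begin{itemize}
\item There is $c>0$ such that $\rho(P)\leq e^{-cn/\log n}$ whenever $P$ has
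height at most two.
\item For every $w$ there is $c_w>0$ such that $\rho(P)\leq e^{-c_wn}$ whenever
$P$ is graded and has width at most $w$.
\item There are constants $w_0$ and $c_0>0$, and arbitrarily large ordered sets
$P$ of width at most $w_0$, with a least and a greatest element, such that
$\rho(P)\geq c_0$.
\end{itemize}
\end{thm}

Thus Schr\"oder's theorem extends to every width for graded sets, but not in
general. Since dimension is at most width, the conjecture also fails in bounded
dimension. The third assertion also shows that B\'ona's hypothesis on the height
cannot be dropped. Our $w_0$ is enormous, and we do not determine the least width
at which the conjecture fails. Nor do we claim that the rate in the first
assertion is sharp.

The method is taken from the work of van Opstall and Veliche \cite{OV} on cubic
graphs, which refines a bound of Wormald \cite{W}. They count automorphisms by
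exhaustion: the part of the graph on which the map is known is enlarged one
piece at a time, and each piece contributes only the symmetry it has left once
its point of attachment is held still. Their extremal graphs carry many
independently symmetric appendages. In height two, an exhaustion in which each
step is charged to the new orbits it creates gives the bound we need.

For the third assertion we apply the same scheme to all endomorphisms. We stack
highly symmetric blocks in boundedly many columns, and link the columns so that a
block whose neighbours stay roughly in place can only undergo an automorphism.
Blocks come in many types. A block has far fewer maps into blocks of other
types than it has automorphisms, and the types are arranged so that few
displaced blocks can find their own type. Displacing blocks therefore loses more
maps than it gains. Finally, away from the two ends of $P$ no small set of blocks
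can be displaced, so the total contribution of all displacements is bounded.

Some other ideas are borrowed. The use of twins and of the action that one orbit
induces on its neighbours is close to \cite{S2}. Collapsing a few consecutive
ranks is the method of \cite{BM}. Lemma \ref{types} is a variant of the
synchronization strings of Haeupler and Shahrasbi \cite{HS}, and the final
summation is the argument of Peierls \cite{Pe}.

Logarithms are natural, and $[m]=\{1,\dots,m\}$. For $O\subseteq P$, we write
$\up O$ for the set of elements greater than or equal to some element of $O$, and
define $\dn O$ dually. If $O$ is an antichain, then $\up O\cap\dn O=O$.

\section{Technicalities}

\begin{prop}\label{inequalities}
For positive integers $m,m_1,\dots,m_k$:
\begin{itemize}
\item $m^m/m!\geq 2^{m-1}$;
\item $m!\leq\left(\frac{m+2}{2}\right)^{m-1}$;
\item $\prod_j m_j!\leq\bigl(1+\sum_j(m_j-1)\bigr)!$.
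\end{itemize}
\end{prop}

\begin{proof}
The first follows by induction from $(1+1/m)^m\geq2$. The second is the
inequality of the means for $2,\dots,m$. The third follows from
$a!\,b!\leq(a+b-1)!$.
\end{proof}

\begin{lem}\label{connected}
In a graph of maximum degree at most six, a given vertex lies in at most $36^k$
connected sets of $k$ vertices.
\end{lem}

\begin{proof}
Each such set is the vertex set of a walk of length $2k-2$ from the given vertex,
obtained by going around a spanning tree.
\end{proof}

\begin{lem}\label{local}
Consider finitely many independent random variables and finitely many events,
each event having a positive integer size. Suppose that an event of size $k$ is
determined by at most $2k$ of the variables and has probability at most
$2^{-10k}$, and that each variable is involved in at most $64^k$ events of size
$k$. Then with positive probability none of the events occurs.
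\end{lem}

\begin{proof}
By the Lov\'asz Local Lemma \cite[Lemma 5.1.1]{AS}, it suffices to find
$\xi_A\in[0,1)$ with $\Pr(A)\leq \xi_A\prod_B(1-\xi_B)$ for every event $A$, the
product being over the other events that share a variable with $A$. Put
$\xi_A=256^{-k}$ if $A$ has size $k$. The product of $1-\xi_B$ over the events
involving one given variable is at least $1-\sum_{k\geq1}4^{-k}>1/2$. So the
right side is at least $256^{-k}2^{-2k}=2^{-10k}$.
\end{proof}

\section{Eliminating sets of height two and narrow graded sets}

Let $P$ be connected of height two, with minimal elements $A$ and maximal
elements $B$. Regard it as a bipartite graph, of maximum degree $\Delta$. Call
two elements of $A$ {\em twins} if they have the same neighbours. Let $G$ be the
group of permutations of $B$ induced by $\Aut~P$.

\begin{lem}\label{exhaustion}
$|G|\leq n\left(\frac{\Delta+2}{2}\right)^{|B|}$.
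\end{lem}

\begin{proof}
Identify twins. Then $G$ acts faithfully on the resulting connected graph, in
which a vertex outside $B$ is determined by its neighbours. We descend from the
stabilizer of a vertex of $B$, which has index at most $n$, to the trivial group.

Let $H\neq1$ be the group reached so far. It fixes some vertex and moves another,
so some fixed vertex $u$ has a neighbour which is moved. Pass to the pointwise
stabilizer $H'$ in $H$ of the neighbours of $u$. This is a proper normal subgroup
of $H$, of index at most $\Delta!$. Suppose that the $j$th orbit of $H$ on $B$
splits into $m_j$ orbits of $H'$. The number of orbits on $B$ then increases by
$k=\sum(m_j-1)$.

An element of $H$ which preserves each $H'$-orbit on $B$ lies in $H'$. Indeed, a
neighbour of $u$ in $B$ is an $H'$-orbit by itself, and a neighbour of $u$ outside
$B$ is determined by its neighbourhood, which is a union of $H'$-orbits. Hence
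$[H:H']\leq\prod m_j!\leq(k+1)!$. With $m=\min(k+1,\Delta)$, Proposition
\ref{inequalities} gives
\[
[H:H']\leq m!\leq\left(\tfrac{\Delta+2}{2}\right)^{k}.
\]
The numbers $k$ from all the steps add up to at most $|B|$.
\end{proof}

\begin{thm}\label{heighttwo}
The first assertion of Theorem \ref{main} holds.
\end{thm}

\begin{proof}
Suppose first that $P$ is connected. By duality we may assume that some $a\in A$
has degree $\Delta$. Let $D$ be the largest degree in $B$ and put
$\lambda=\log(D+1)$, so that $\log2\leq\lambda\leq\log n$. We may send all of $A$
to $a$ and map $B$ arbitrarily into $\up\{a\}$. This and its dual give
\begin{equation}\label{stars}
|\End~P|\geq(\Delta+1)^{|B|},\qquad |\End~P|\geq e^{\lambda|A|}.
\end{equation}
Let the twin classes in $A$ have sizes $m_j\leq D$, and put
$\sigma=\sum(m_j-1)$. Each element of $G$ extends to exactly $\prod m_j!$
automorphisms and to at least $\prod m_j^{m_j}$ endomorphisms. Therefore
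\begin{equation}\label{twins}
\rho(P)\leq2^{-\sigma},\qquad |\Aut~P|\leq e^{\lambda\sigma}|G|.
\end{equation}
By the first inequality we may assume $\sigma<n/(100\log n)$. In particular
$\sigma\leq n/4$.

{\bf Case 1:} $|B|\leq\lambda n/(4\log n)$. Then $|A|\geq3n/4$. Since
$|G|\leq n^{|B|}$, (\ref{stars}) and (\ref{twins}) give
\[
\log\rho(P)\leq\lambda\sigma+|B|\log n-\lambda|A|\leq-\lambda n/4.
\]

{\bf Case 2:} $|B|>\lambda n/(4\log n)$. Since $2(\Delta+1)/(\Delta+2)\geq4/3$,
Lemma \ref{exhaustion} gives
\[
\log\rho(P)\leq\log n+\lambda\sigma-|B|\log\tfrac43
\leq\log n-\frac{\lambda n}{20\log n}.
\]

This proves the bound for large connected $P$. Constant maps show that
$\rho(P)<1$ whenever $n\geq2$, so after decreasing $c$ it holds for all connected
$P$.

In general, let $P$ have $m_j$ components isomorphic to $Q_j$, where the $Q_j$
are pairwise non-isomorphic. Mapping each component into an isomorphic one shows
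that
\[
\rho(P)\leq\prod_j\frac{m_j!}{m_j^{m_j}}\,\rho(Q_j)^{m_j}.
\]
A component $Q$ with at least two elements contributes a factor at most
$e^{-c|Q|/\log n}$. If there are $m\geq1$ isolated points, they contribute at most
$2^{1-m}$. The bound follows after decreasing $c$ again.
\end{proof}

\begin{thm}\label{graded}
The second assertion of Theorem \ref{main} holds.
\end{thm}

\begin{proof}
By Dilworth's theorem \cite{D}, $P$ is a union of $w$ chains, which we extend to
maximal chains. Let $y_i(k)$ be the element of rank $k$ on the $i$th of these.
For $k\leq k'$ put
\[
R(k,k')=\{(i,j): y_i(k)\leq y_j(k')\}.
\]
These relations on $[w]$ are reflexive. Since $P$ is graded, $R(k,k'')$ is the
composite of $R(k,k')$ and $R(k',k'')$ whenever $k\leq k'\leq k''$. In particular
$R(k,k')$ can only grow when the interval $[k,k']$ grows.

By Ramsey's theorem there is $M=M(w)$ such that any $M$ consecutive ranks include
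$k_0<\dots<k_{w+2}$ for which all $R(k_a,k_{a'})$ with $a<a'$ equal one relation
$R$. This $R$ is reflexive and transitive. Number its equivalence classes
$1,2,\dots$ along a linear extension. Every element $y=y_i(k)$ with
$k_0\leq k\leq k_{w+2}$ has a well-defined class $\kappa(y)$, that of $i$, and
$\kappa$ is order-preserving for the order induced by $R$.

For each class $a$ choose an element $z_a$ of that class and of rank $k_a$. Then
$a\mapsto z_a$ is order-preserving. Moreover $z_a$ lies above every element of
class $a$ and rank $k_0$, and below every element of class $a$ and rank
$k_{w+2}$. Let $Z$ consist of the elements with rank strictly between $k_0$ and
$k_{w+2}$. Send each $y\in Z$ to $z_{\kappa(y)}$ and fix all other elements.
Checking covering pairs shows that this is an endomorphism. It maps $Z$ to a
proper subset of itself, because $|Z|\geq w+1$. Also $|Z|\leq Mw$.

There are at least $n/w$ ranks, so we obtain $\lfloor n/(Mw)\rfloor$ disjoint
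sets $Z$. For a subfamily $S$ of them, let $\psi_S$ be the composite of the
corresponding maps. If $\alpha\in\Aut~P$, the image of $\psi_S\alpha$ determines
$S$. Since $\alpha$ preserves rank, $\psi_S\alpha$ also determines $\alpha$ outside
the members of $S$. So each such map comes from at most $((Mw)!)^{|S|}$
automorphisms. Summing over $S$ gives
\[
1/\rho(P)\geq\bigl(1+1/(Mw)!\bigr)^{\lfloor n/(Mw)\rfloor}.
\]
The finitely many $P$ with $n<Mw$ are absorbed into $c_w$.
\end{proof}

\section{The candidate ordered sets}

We fix the constants
\[
s=2^{2000},\qquad r=10^4,\qquad h_i=r^{2(s-i)+1}\quad(i\in[s]),
\]
\[
t=4h_1+6,\qquad d=100(4t+2),\qquad p=2d+1.
\]
The candidates depend on two further integers $x$ and $L$. We will fix a large
$x$ and then let $L$ grow. The notation $o(\cdot)$ refers to $x\to\infty$ and is
uniform in $L$. For $i\in[s]$ put
\[
m_i=x^{r^i},\qquad q_i=r^ix^{r^s-r^i},\qquad
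N=q_ih_im_i\log m_i=r^{2s+1}x^{r^s}\log x.
\]
Note that $N$ does not depend on $i$.

\begin{defn}
\
\begin{itemize}
\item $K(m)$ has elements $\alpha_j,\beta_j,\gamma_j,\delta_j$ $(j\in[m])$. Its
relations are $\alpha_j<\beta_j$, $\gamma_j<\beta_j$, $\gamma_j<\delta_j$, and
$\alpha_j<\delta_k$ for $j\neq k$.
\item A {\em tower of type $i$} consists of $h_i$ copies of $K(m_i)$, its
{\em storeys}, each lying entirely below the next.
\item A {\em block of type $i$} is obtained from a copy of $K(q_i)$, its
{\em base}, by placing a separate tower of type $i$ above each $\beta_j$ and then
adjoining a least and a greatest element. In a block $T$ these two elements are
denoted by $0_T$ and $1_T$.
\item The {\em classes} of $T$ are $\{0_T\}$, $\{1_T\}$, the four sets of base
elements with a given letter, and the $4h_i$ sets of tower elements with a given
storey number and letter. They are antichains. We list them as
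$T[1],\dots,T[t]$, with repetitions if there are fewer than $t$.
\end{itemize}
\end{defn}

Let $b$ be the largest size of a block. Then $\log b=(1+o(1))r^s\log x$.

\begin{lem}\label{block}
An endomorphism of a block $T$ which maps each class into itself is an
automorphism. The number $\mu(T)$ of these maps is at least $e^{(1-o(1))N}$.
\end{lem}

\begin{proof}
For a letter-preserving endomorphism of $K(m)$, the first three families of
relations force the same map of indices on all four letters. The fourth family
forces this map to be injective. So a class-preserving endomorphism of $T$
permutes the indices of the base. It must then permute the towers accordingly,
and it is bijective on each storey. For type $i$ we get
$\mu(T)=q_i!\,(m_i!)^{q_ih_i}$, and Stirling's formula applies.
\end{proof}

A {\em site} is a pair $z=(z_1,z_2)\in[L]^2$. The sites with a given value of
$z_1+z_2$ form a {\em diagonal}, numbered by that value. The diagonals have
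lengths $1,2,\dots,L,\dots,2,1$. List the sites diagonal by diagonal, and by
increasing $z_1$ within each diagonal. The {\em position} of a site is its number
in this list. Put
\[
E=[t]\times\{+,-\}\times\{1,2\},\qquad V=(\mathbb Z/p)^E,\qquad
u_1=(1,0),\quad u_2=(0,1),
\]
and let $\mathbf 1_e$ $(e\in E)$ be the standard generators of $V$.

\begin{defn}\label{candidates}
Take one block $T=(v,z)$ for each $v\in V$ and each site $z$. The types will be
chosen in Lemma \ref{types}. The blocks with a given $v$ form a {\em column}. For
$e=(c,\pm,k)\in E$ and an integer $a$, write $T+ae=(v+a\mathbf 1_e,\,z+au_k)$ if
this block exists. Order the union of the blocks by the transitive closure of the
following relations:
\begin{itemize}
\item the order within each block;
\item $1_T<0_{T'}$ if $T'$ is in the column of $T$ and has the next position;
\item $1_T<y$ for all $y\in(T+e)[c]$, if $e=(c,+,k)$;
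\item $y<0_{T+e}$ for all $y\in T[c]$, if $e=(c,-,k)$.
\end{itemize}
Adjoin a least element $\hat0$ and a greatest element $\hat1$, with positions $0$
and $L^2+1$. The result is $P_L$.
\end{defn}

An element of a block has the column, diagonal and position of that block. A
{\em path} is an increasing sequence of defining relations. Relations of the last
two kinds are {\em cross steps in direction $e$}. Each one raises the diagonal by
exactly one.

Every defining relation between different blocks raises the position. So $P_L$
is an ordered set, each block keeps its own order, and blocks and towers are
convex. An antichain meets at most one block of each column, so the width is at
most $|V|b$, which does not depend on $L$. Class-preserving automorphisms of the
blocks can be chosen independently, whence
\begin{equation}\label{autlower}
|\Aut~P_L|\geq\prod_T\mu(T).
\end{equation}

\begin{lem}\label{geometry}
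\
\begin{enumerate}
\item Comparable elements on the same diagonal lie in the same column.
\item If $y\leq y'$ lie in one column and their diagonals differ by less than
$p$, then the interval $[y,y']$ lies in that column.
\item Let $T'=T-ae$, where $e=(c,+,k)$ and $1\leq a<p$. Then $1_{T'}$ is below
every element of $T[c]$, and every $y\geq0_{T'}$ in the column of $T$ belongs to
$\up T[c]$.
\item Let $T'=T+ae$, where $e=(c,-,k)$ and $1\leq a<p$. Then $0_{T'}$ is above
every element of $T[c]$, and every $y\leq1_{T'}$ in the column of $T$ belongs to
$\dn T[c]$.
\end{enumerate}
\end{lem}

\begin{proof}
A path within one diagonal has no cross steps, which gives (1). In (2), a path
from $y$ to $y'$ has fewer than $p$ cross steps, and the number in each direction
is divisible by $p$. So it has none.

The first claim of (3) follows by transitivity. The second is clear if $y$ is on
a later diagonal than $T$. Otherwise a path from $0_{T'}$ to $y$ has at most $a$
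cross steps, and the number in direction $e$ is congruent to $a$ modulo $p$. So it
has exactly $a$ cross steps, all in direction $e$. Its other steps must then
preserve the diagonal, and so cannot decrease $z_1$. Hence the last cross step
ends in $T''[c]$, where $T''$ is $T$ or a later block of the same column. Thus
$y\in\up T[c]$. The proof of (4) is dual.
\end{proof}

It remains to choose the types. A set $I$ of consecutive sites which meets
$\ell\geq2$ diagonals contains $\ell-2$ whole ones. Each length occurs at most
twice, so $|I|\geq(\ell-2)^2/4$. There is therefore a constant $k_0$, depending
only on $|V|$, such that
\begin{equation}\label{long}
|V|^{\ell}\leq2^{|I|}\quad\text{whenever $|I|\geq k_0$ and $I$ meets $\ell$
diagonals.}
\end{equation}

\begin{defn}
Let $v\in V$ and let $I$ be a set of consecutive sites. A {\em shadow} on $(v,I)$
is a map $\phi$ from a subset $J\subseteq I$ to the blocks with sites in $I$, such
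that:
\begin{itemize}
\item $\phi(z)\neq(v,z)$ for all $z\in J$;
\item the position of $\phi(z)$ weakly increases with that of $z$;
\item values of $\phi$ on the same diagonal lie in the same column;
\item if $|I|<k_0$, then all values of $\phi$ lie in column $v$.
\end{itemize}
It is {\em faithful} if $\phi(z)$ has the same type as $(v,z)$ for all $z\in J$.
\end{defn}

\begin{lem}\label{types}
The types can be chosen so that every faithful shadow has $|J|<|I|/100$.
\end{lem}

\begin{proof}
Choose the types independently and uniformly from $[s]$. For each shadow with
$|I|=k$ and $|J|\geq k/100$, consider the event that it is faithful, and give
this event size $k$. It involves at most $2k$ blocks. The graph on these blocks
which joins $(v,z)$ to $\phi(z)$ has at least $|J|$ vertices, and each component
has at least two. So the probability is at most $s^{-|J|/2}\leq2^{-10k}$.

Given $(v,I)$, there are at most $2^k$ choices of $J$, at most $4^k$ choices for
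the positions of the values, and by (\ref{long}) at most $2^k$ choices for their
columns. If a given block is involved, there are at most $k$ possibilities for
$I$. There is one possibility for $v$ if $k<k_0$, and there are $|V|\leq2^k$
otherwise. So each block is involved in at most $k\,32^k\leq64^k$ events of size
$k$, and Lemma \ref{local} applies.
\end{proof}

From now on the types are chosen in this way.

\section{Some reductions}

Throughout this section $f$ is an endomorphism of $P_L$.

\begin{defn}
The {\em span} of a block $T$ is the interval $[f(0_T),f(1_T)]$, which contains
$f(T)$. We say that $T$ is
\begin{itemize}
\item {\em rigid} if $f$ maps each class of $T$ into itself;
\item {\em present} if its span meets $T$, and {\em lost} otherwise;
\item {\em matched} if its span meets a block of the same type as $T$;
\item {\em high} if $f(1_T)\geq0_T$, and {\em low} if $f(0_T)\leq1_T$.
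\end{itemize}
Let $W=W(f)$ be the set of blocks which are not rigid. A {\em run} is a maximal
set of consecutive blocks of one column that all belong to $W$.
\end{defn}

Rigid blocks are present, and present blocks are both high and low. Put
$C=2|V|(d^2+k_0^2)$. The estimate we are after is the following.

\begin{thma}
If $x$ is large enough, then for every $L$ and every set $W$ of blocks, the number
of $f\in\End~P_L$ with $W(f)=W$ is at most
\[
e^{(5C+1)N}\,e^{-N|W|/2}\,|\Aut~P_L|.
\]
\end{thma}

We prove this in the next section. Here we restrict the possible sets $W$, and
show that few of their blocks are matched.

\begin{lem}\label{pin}
Suppose that the span of $T$ lies in the column of $T$, and let $1\leq a<p$.
\begin{itemize}
\item If $e=(c,+,k)$ and $T-ae$ is high, then $f(T[c])\subseteq\up T[c]$.
\item If $e=(c,-,k)$ and $T+ae$ is low, then $f(T[c])\subseteq\dn T[c]$.
\end{itemize}
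If both inclusions hold for every $c$, then $T$ is rigid.
\end{lem}

\begin{proof}
In the first case let $T'=T-ae$ and $y\in T[c]$. By Lemma \ref{geometry}(3) we
have $f(y)\geq f(1_{T'})\geq0_{T'}$, and hence $f(y)\in\up T[c]$. The second case
is dual. The last claim holds because classes are antichains.
\end{proof}

\begin{lem}\label{runs}
Let a run occupy the positions $j+1,\dots,j+k$. Then all elements in the spans of
its blocks have positions in $[j,j+k+1]$. If the sites of the run contain no whole
diagonal, these spans lie in the column of the run.
\end{lem}

\begin{proof}
The blocks $T^-$ and $T^+$ immediately before and after the run are rigid if they
exist, so $f$ fixes $1_{T^-}$ and $0_{T^+}$. This gives the first claim, the
corresponding bound being trivial when one of them does not exist. If the run
contains no whole diagonal, it contains neither the first site nor the last. Then
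both $T^-$ and $T^+$ exist, their diagonals differ by at most one, and Lemma
\ref{geometry}(2) applies.
\end{proof}

Call two sites {\em adjacent} if they differ by $u_1$ or $u_2$, or have consecutive
positions. This defines a graph of maximum degree at most six. Let $\overline W$
be the set of sites of the blocks in $W$.

\begin{lem}\label{components}
Every connected component of $\overline W$ contains a whole diagonal.
\end{lem}

\begin{proof}
Suppose that a component $Y$ does not. A run with a site in $Y$ has all its sites
in $Y$. So by Lemma \ref{runs}, every block with site in $Y$ has its span in its
own column (for rigid blocks this is clear).

We show by induction on position that every such block $T$ satisfies
$f(T[c])\subseteq\up T[c]$ for all $c$, and in particular is high. Its site $z$ is
not $(1,1)$, so $z-u_k$ is a site for some $k$. That site is either in $Y$ or
outside $\overline W$. In both cases all blocks at that site are high, and Lemma
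\ref{pin} with $a=1$ gives the inclusions.

Dually, since $(L,L)\notin Y$, downward induction gives
$f(T[c])\subseteq\dn T[c]$. So all blocks with site in $Y$ are rigid, which
contradicts $Y\subseteq\overline W$.
\end{proof}

\begin{lem}\label{present}
At most $|W|/100+2|V|d^2$ blocks of $W$ are present.
\end{lem}

\begin{proof}
The {\em rays} of a block $T$ are the following sets of $d$ blocks, whenever all
$d$ exist:
\begin{itemize}
\item the $d$ blocks just before $T$ in its column, and the $d$ just after it;
\item $\{T-ae:a\in[d]\}$ for each $e=(c,+,k)$;
\item $\{T+ae:a\in[d]\}$ for each $e=(c,-,k)$.
\end{itemize}
There are $4t+2$ kinds of ray. Set aside the blocks whose site has both
coordinates at most $d$, or both greater than $L-d$. There are at most $2|V|d^2$
of these. Any other block $T$ has both column rays. For each $c$ and each sign it
also has a ray for at least one value of $k$.

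Suppose that every ray of such a $T$ contains a present block. Take present blocks
$T^-$ and $T^+$ in its column rays. The span of $T$ lies in $[0_{T^-},1_{T^+}]$,
and so in the column of $T$ by Lemma \ref{geometry}(2), since $2d<p$. The other
rays and Lemma \ref{pin} now show that $T$ is rigid.

Hence every present block of $W$ which was not set aside has a ray consisting of
lost blocks. Two such rays of the same kind, belonging to different present blocks,
are disjoint, for otherwise one of the two blocks would lie in the ray of the
other. Lost blocks belong to $W$, so the number of these rays is at most
$(4t+2)|W|/d=|W|/100$.
\end{proof}

\begin{prop}\label{matched}
At most $|W|/25+C$ blocks of $W$ are matched.
\end{prop}

\begin{proof}
In view of Lemma \ref{present}, we count the blocks which are lost and matched.
Consider a run in column $v$ with positions $j+1,\dots,j+k$. Let $I$ be the set of
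sites with positions in $[j,j+k+1]$, so that $k\leq|I|\leq3k$.

{\bf Case 1:} $|I|<k_0$ and the sites of the run contain a whole diagonal. That
diagonal has length less than $k_0$, so the run lies among the first or last
$k_0^2$ blocks of its column. Together these runs contain at most $2|V|k_0^2$
blocks.

{\bf Case 2:} all other runs. For each lost and matched block $(v,z)$ of the run,
choose an element of its span which lies in a block of the same type, and call
that block $\phi(z)$. Then $\phi(z)\neq(v,z)$. The chosen elements weakly increase
with the position of $z$. So by Lemmas \ref{geometry}(1) and \ref{runs}, $\phi$ is
a faithful shadow on $(v,I)$. By Lemma \ref{types} the run has fewer than $3k/100$
lost and matched blocks.

Summing over the runs and adding the bound of Lemma \ref{present} gives the
result.
\end{proof}

\section{Proof of the Main Theorem}

The first two assertions are Theorems \ref{heighttwo} and \ref{graded}. We deduce
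the third from Theorem A, whose proof occupies the rest of the section.

\begin{proof}[Proof of the third assertion]
Fix $x$ so large that Theorem A holds and
$\theta=2^{|V|}e^{-N/2}\leq1/144$. A set of sites $U$ equals $\overline W$ for at
most $2^{|V||U|}$ sets $W$, each with $|W|\geq|U|$. Let $Y$ range over the
connected sets of sites which contain a whole diagonal. By Lemma \ref{components},
every $U$ that occurs is a disjoint union of such sets. Hence
\[
\frac1{\rho(P_L)}\leq e^{(5C+1)N}\sum_U\theta^{|U|}
\leq e^{(5C+1)N}\prod_Y\bigl(1+\theta^{|Y|}\bigr).
\]
At most $2k$ diagonals have length at most $k$. By Lemma \ref{connected},
\[
\sum_Y\theta^{|Y|}\leq\sum_{k\geq1}2k\,(36\theta)^k\leq\frac89.
\]
Thus $\rho(P_L)\geq c_0=e^{-(5C+1)N-1}$, and $P_L$ has width at most $w_0=|V|b$.
Neither constant depends on $L$.
\end{proof}

We count endomorphisms by exhaustion. First we choose the images of the least and
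greatest elements of the blocks, and then we add one block at a time. The next
lemma bounds the gain from one block.

\begin{lem}\label{oneblock}
Let $x$ be large enough. Let $T$ be a block of type $i$, let $y\leq y'$ in $P_L$,
and let $g-1$ be the difference of their positions. Put $\chi=1$ if $[y,y']$ meets
a block of type $i$, and $\chi=0$ otherwise. The number of order-preserving maps
$T\to P_L$ with $0_T\mapsto y$ and $1_T\mapsto y'$ is at most
$e^{N(g/100+5\chi)}$.
\end{lem}

\begin{proof}
There are at most $|V|b$ elements in each position, so $[y,y']$ has at most
$|V|bg$ elements. Mark one element in each storey of each tower of $T$. The base
and the marked elements have at most $(|V|bg)^{q_i(4+h_i)}\leq e^{o(N)g}$ possible
systems of images. Fix one.

Consider a tower of $T$. Let $y_1\leq\dots\leq y_{h_i}$ be the images of its marked
elements, and put $y_0=y$ and $y_{h_i+1}=y'$. The $k$th storey has $4m_i$ elements,
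all mapped into $J_k=[y_{k-1},y_{k+1}]$. We estimate $\sum_k\log|J_k|$, ignoring
indices with $|J_k|=1$.

Partition $P_L$ into {\em cells}: its towers, and the singletons outside towers.
Cells are convex. A chain meets at most one block in each position, and within a
block it meets at most one tower and four other cells. So the chain $(y_k)$ meets
at most $g$ towers and at most $5g$ cells. There are three kinds of index $k$.

{\bf Case 1:} $y_{k-1}$ and $y_{k+1}$ lie in different cells. Each change of cell
accounts for at most two indices, so there are at most $10g$ of them. If $g_k$ is
the difference of the positions of $y_{k+1}$ and $y_{k-1}$, then
$|J_k|\leq|V|b(g_k+1)$ and $\sum g_k\leq2g$. These indices contribute at most
\[
10g\log(|V|b)+2g\leq(10+o(1))\,g\,r^{2s-i}\log x.
\]

{\bf Case 2:} $y_{k-1}$ and $y_{k+1}$ lie in one tower, of type $j>i$. Then
$|J_k|\leq4h_jm_j$. This tower has height $2h_j$, so it accounts for at most $4h_j$
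indices with $|J_k|>1$. Since $h_jr^j=r^{2s+1-j}\leq r^{2s-i}$, all such towers
together contribute at most $(4+o(1))\,g\,r^{2s-i}\log x$.

{\bf Case 3:} $y_{k-1}$ and $y_{k+1}$ lie in one tower, of type $j\leq i$. Again
$|J_k|\leq4h_jm_j$, and $j=i$ is possible only if $\chi=1$. There are at most $h_i$
indices, so the contribution is at most
\[
(1+o(1))\,h_i(r^{i-1}+\chi r^i)\log x=(1+o(1))(1+\chi r)\,r^{2s-i}\log x.
\]

Altogether $\sum_k\log|J_k|\leq(1+o(1))(15g+\chi r)\,r^{2s-i}\log x$, uniformly in
$g$. To account for all elements of all towers we multiply by
$4m_iq_i=4r^ix^{r^s}$. The logarithm of the number of maps is therefore at most
\[
o(N)\,g+(1+o(1))\left(\frac{60g}{r}+4\chi\right)N.
\]
As $r=10^4$, this is at most $N(g/100+5\chi)$ for large $x$.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Lemma \ref{block}, there are $\prod_{T\notin W}\mu(T)$ possibilities for $f$ on
the rigid blocks.

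Next choose $f(0_T)$ and $f(1_T)$ for $T\in W$. By Lemma \ref{runs}, on a run of
$k$ blocks their positions form a weakly increasing sequence of length $2k$ in a
set of size $k+2$. This gives at most $16^k(|V|b)^{2k}$ choices for the run.
Looking at the first and last blocks of one column, we also see that $f(\hat0)$
and $f(\hat1)$ each have at most $|W|+2$ possible positions. The total number of
choices at this stage is at most $(8|V|b)^{2|W|+2}$.

Keep only the choices that extend to some $f$ with $W(f)=W$. Each of them
determines the spans, and hence the numbers $g(T)$ and $\chi(T)$ of Lemma
\ref{oneblock}. On a run of $k$ blocks we have $\sum(g(T)-1)\leq k+1$, so
$\sum_{T\in W}g(T)\leq3|W|$. Proposition \ref{matched} gives
$\sum_{T\in W}\chi(T)\leq|W|/25+C$. By Lemma \ref{oneblock}, the number of ways to
complete $f$ is at most
\[
\exp\left(N\left(\tfrac{23}{100}|W|+5C\right)\right).
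\]

For large $x$ we have $(8|V|b)^2\leq e^{N/10}$, and $\mu(T)\geq e^{9N/10}$ for every
block $T$. Multiply the three counts and divide by (\ref{autlower}). The number of
$f$ with $W(f)=W$, divided by $|\Aut~P_L|$, is then at most
\[
\exp\left(N\left(\tfrac1{10}+\tfrac{23}{100}-\tfrac9{10}\right)|W|
+N\left(5C+\tfrac1{10}\right)\right)\leq e^{(5C+1)N}e^{-N|W|/2}.\qedhere
\]
\end{proof}

\end{document}
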